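# Constant mean curvature surfaces with arbitrary conformal structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every open Riemann surface admits a proper conformal immersion into $\mathbb R^3$ with any prescribed nonzero constant mean curvature, and that these immersions satisfy a Runge approximation theorem. The same holds in $\mathbb H^3$ for $|H|>1$. It holds in $\mathbb S^3$ for every $H$, with "complete" in place of "proper". We also construct complete examples in arbitrarily small balls. In particular, an open hemisphere of $\mathbb S^3$ contains complete immersed minimal surfaces, which answers a question of Choe.

## 1. Introduction

Let $X$ be $\mathbb R^3$, $\mathbb S^3$ or $\mathbb H^3$, of curvature $\kappa=0,1,-1$. An *$H$-immersion* is a conformal immersion of a Riemann surface into $X$ with constant mean curvature $H$.

When $H^2+\kappa=0$ there is a finite-dimensional Weierstrass representation, and the existence theory is well developed.

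- Every open Riemann surface is a proper minimal surface in $\mathbb R^3$ (Alarcón–López [AL]).
- Every open Riemann surface is a complete [ACH], and even a proper [AH], surface with $H=1$ in $\mathbb H^3$.
- There are complete bounded minimal discs in $\mathbb R^3$ (Nadirashvili [Na]). The disc can be replaced by any bordered Riemann surface [AF2, ADFL].

When $H^2+\kappa>0$ one has instead the loop group representation of Dorfmeister, Pedit and Wu [DPW]. Its period problem is infinite-dimensional, and the surface is recovered through a non-explicit factorization. Brander and Dorfmeister [BD] used it to deform any simply connected minimal surface into surfaces of nonzero constant mean curvature. They observed that closing properties are in general lost.

Complete examples with nontrivial topology have come from reflection [La], gluing [Ka, MPP], and special potentials [Bo, SKKR, Tr, HHT]. For instance, Mazzeo, Pacard and Pollack [MPP] realize in $\mathbb R^3$ every sphere with finitely many, and at least three, punctures. To my knowledge, neither an existence theorem for general conformal types nor a Runge theorem was known in this range. We prove both.

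A compact subset $K$ of an open Riemann surface $M$ is *Runge* if $M\setminus K$ has no relatively compact component. Approximation on a compact set means approximation in $C^k$ for any given $k$.

**Theorem A.** *Let $H^2+\kappa>0$, let $M$ be a connected open Riemann surface, and let $K\subset M$ be a Runge compact set, possibly empty. Every $H$-immersion of a neighbourhood of $K$ into $X$ can be approximated on $K$ by complete $H$-immersions $M\to X$. If $X=\mathbb R^3$ or $\mathbb H^3$, these can be chosen proper.*

If $H^2+\kappa<0$, the Gauss curvature is at most $H^2+\kappa$, so the Ahlfors–Schwarz lemma excludes $H$-immersions of $\mathbb C$. Together with [AL, AH], Theorem A therefore settles the existence question in all space forms.

**Corollary.** *Every open Riemann surface admits a complete $H$-immersion into $X$ if and only if $H^2+\kappa\ge0$. For $\kappa\le 0$ the same holds with "proper" in place of "complete".*

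**Theorem B.** *Let $H^2+\kappa>0$, and let $L$ be a compact connected domain with real analytic boundary in an open Riemann surface. Every $H$-immersion of a neighbourhood of $L$ is a uniform limit on $L$ of continuous maps that restrict to complete $H$-immersions of $\operatorname{int}L$. Moreover, $\operatorname{int}L$ admits a complete $H$-immersion into any open ball of $X$.*

Choe [Ch] asked whether a complete immersed minimal surface in $\mathbb S^3$ can lie in an open hemisphere. Bessa and Pessoa [BP] recently gave obstructions under additional hypotheses. Theorem B shows that the answer is yes.

Finally, we close the periods in the passage from minimal to non-minimal surfaces. Unlike the deformation in [BD], ours need not fix the Hopf differential.

**Theorem C.** *Let $f:M\to\mathbb R^3$ be a conformal minimal immersion of a connected open Riemann surface. There are proper $h$-immersions $f_h:M\to\mathbb R^3$, $h\neq0$, converging to $f$ smoothly on compact sets as $h\to0$.*

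**Method.** Section 3 shows that the period problem on an open surface is always unobstructed. Section 5 transfers to loop groups the spinorial Riemann–Hilbert method of Alarcón and Forstnerič [AF2].

The main difficulty is properness. For minimal surfaces one keeps a harmonic coordinate fixed while deforming the others, and no such coordinate is available here. Section 6 gives a substitute. We bound the distance to the origin from below in terms of a *single column* of the holomorphic frame. We then construct a deformation, analogous to that of López and Ros, which at each point of an arbitrarily wide collar nearly freezes one of the two columns.

We use the following standard facts on open Riemann surfaces [AFL, Chapter 1]. Holomorphic line bundles are trivial. Every map to $\mathbb C^*$ is homotopic to a holomorphic one. Holomorphic 1-forms can have arbitrary periods. There is a Cauchy kernel. Mergelyan's theorem holds on Runge compact sets.

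## 2. The loop group representation

From now on $H^2+\kappa>0$. After a reflection we may assume $H\geq 0$, and after scaling we may assume $H=2$ in $\mathbb R^3$. Put
$$E=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad T=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.$$
Let $e_1,e_2$ be the standard basis of $\mathbb C^2$. Let $V$ be the space of traceless Hermitian $2\times2$ matrices, with inner product $\frac12\operatorname{tr}(xy)$.

For a fixed large $\varrho>1$, let $\mathcal A$ be the Banach algebra of series $\sum x_k\lambda^k$ with $\sum|x_k|\varrho^{|k|}<\infty$. Let $\mathcal A^+$ be the subalgebra of power series. We use the following groups:

- $G=SL_2(\mathcal A)$ and $G^+=SL_2(\mathcal A^+)$;
- $U\subset G$, the loops that are unitary on $|\lambda|=1$;
- $\mathcal B\subset G^+$, the loops that are upper triangular at $\lambda=0$;
- $\mathcal B_+\subset\mathcal B$, the contractible subgroup with positive diagonal at $\lambda=0$.

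The Lie algebras of $G,G^+,U$ are $\mathfrak g,\mathfrak g^+,\mathfrak u$.

Multiplication $U\times\mathcal B_+\to G$ is a real analytic diffeomorphism. We write this *Iwasawa decomposition* as $\Phi=FB$. For smooth loops it is [PS, Theorem 8.1.1]. The identity $F=\Phi B^{-1}$ on $\varrho^{-1}\le|\lambda|\le1$ and reflection in the unit circle show that the factors have entries in $\mathcal A$. Analyticity follows from the inverse function theorem.

The group $U$ acts isometrically on $X$, with base point $x_0$, as follows.

- **$\mathbb R^3=V$:** $\;u\cdot x=u(1)xu(1)^{-1}+u'(1)u(1)^{-1}$ and $x_0=0$. Put $\mu=1$, $D=1$, $c=-1$.
- **$\mathbb S^3=SU(2)$:** $\;u\cdot x=u(\mu)xu(1)^{-1}$ and $x_0=I$. Here $H=\cot(D/2)$ with $0<D\le\pi$, and $\mu=e^{iD}$, $c=i(1-\bar\mu)$.
- **$\mathbb H^3=\{x=x^*>0,\ \det x=1\}$:** $\;u\cdot x=u(\mu)xu(\mu)^*$ and $x_0=I$. Here $H=\coth(D/2)$, $\mu=e^{-D/2}>\varrho^{-1}$, $c=\mu^{-1}-\mu$.

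In each case $U$ maps onto the group of orientation-preserving isometries, and the constant loops give the rotations about $x_0$. Let $U_0$ be the kernel of the action and $\mathfrak u_0$ its Lie algebra. Write $|x|=\operatorname{dist}(x_0,x)$.

Define $\pi:G\to X$ by $\pi(FB)=F\cdot x_0$. Then $\pi(u\Phi b)=u\cdot\pi(\Phi)$ for $u\in U$ and $b\in G^+$. Identify $T_{x_0}X$ with $V$, dividing by $i$ in the spherical case. Since $\mathfrak g=\mathfrak u+\mathfrak g^+$ and $\lambda^{-1}Z-\lambda Z^*\in\mathfrak u$, we have
$$\ker d\pi_I=\mathfrak u_0+\mathfrak g^+,\qquad d\pi_I(\lambda^{-1}Z)=cZ+\bar cZ^*\quad(Z\in\mathfrak{sl}_2\mathbb C).\tag{1}$$

A *potential* on a Riemann surface $W$ is a holomorphic 1-form $\xi=\lambda^{-1}\xi_{-1}+\xi_0+\cdots$ with values in $\lambda^{-1}\mathfrak g^+$, such that $\xi_{-1}$ is nilpotent and nowhere zero. A *frame* of $\xi$ is a $G$-valued solution of $d\Phi=\Phi\xi$ on the universal cover. It *closes* if its monodromy lies in $U_0$. In that case $\pi\circ\Phi$, the factor $B$, and the isometry $[F]$ induced by $F$ are single-valued on $W$.

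**Proposition 2.1** (the DPW representation [DPW, Bo, SKKR]). *Orient $X$ suitably.*

1. *If $\Phi=FB$ is a closing frame of a potential $\xi$, then $f=\pi\circ\Phi$ is an $H$-immersion, and*
$$F^{-1}dF=\lambda^{-1}A+\alpha_0-\lambda A^*,\qquad A=B(0)\xi_{-1}B(0)^{-1},\qquad |df|=|c|\,\|A\|.\tag{2}$$
*Here $\alpha_0$ is $\mathfrak{su}(2)$-valued and $\|A\|^2=\operatorname{tr}AA^*$.*
2. *Every $H$-immersion of an open Riemann surface arises in this way, with $\xi_{-1}=aE$ for a nowhere vanishing holomorphic 1-form $a$.*

We recall why (2) of the proposition holds without simple connectivity. An open surface has a global adapted orthonormal frame. The Gauss–Codazzi equations give a global flat form $\alpha=\lambda^{-1}A+\alpha_0-\lambda A^*$, with $A$ of type $(1,0)$, and a solution of $dF=F\alpha$ inducing that frame. So $F$ has monodromy in $U_0$.

The local solutions of $\bar\partial b=-\alpha^{0,1}b$ define a holomorphic principal $G^+$-bundle. Since $G^+$ is connected, this bundle is trivial by the Oka–Grauert principle for Banach Lie groups [Bu]. A global solution $b$ gives the closing frame $Fb$. The line bundle $\ker\xi_{-1}$ is trivial, so a holomorphic $SL_2(\mathbb C)$ gauge makes $\xi_{-1}=aE$.

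The basic example is
$$\Sigma(\zeta)=\pi(I+\lambda^{-1}\zeta E),\qquad F=\frac1{\sqrt{1+|\zeta|^2}}\begin{pmatrix}1&\lambda^{-1}\zeta\\-\lambda\bar\zeta&1\end{pmatrix}.$$
It parametrizes a punctured geodesic sphere of radius $D/2$ through $x_0$, with length element $|c|\,|d\zeta|/(1+|\zeta|^2)$.

## 3. Closing the periods

Potentials and frames also make sense along a finite graph with smooth edges. There we only require the form to be continuous on each closed edge.

**Lemma 3.1.** *Let $W$ be a connected open Riemann surface that deformation retracts onto a finite graph $\Gamma\ni z_0$. Let $\xi$ be a potential along $\Gamma$ with a closing frame $\Phi$. Let $\xi_m$ be potentials on $W$ converging to $\xi$ uniformly along $\Gamma$.*

*Then for large $m$ there are holomorphic $\mathfrak g^+$-valued 1-forms $\eta_m$, tending to $0$ locally uniformly on $W$, such that the frame $\Phi_m$ of $\xi_m+\eta_m$ with $\Phi_m(z_0)=\Phi(z_0)$ closes.*

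No bound on $\xi_m$ away from $\Gamma$ is assumed.

*Proof.* Choose a spanning tree of $\Gamma$, and let $I_1,\dots,I_n$ be the remaining edges. They determine generators $\gamma_j$ of $\pi_1(W,z_0)$ such that $\gamma_j$ crosses $I_j$ once and crosses no other $I_i$.

For a small $\mathfrak g$-valued form $\omega$ along $\Gamma$, let $M_j(\omega)$ be the monodromy along $\gamma_j$ of the solution for $\xi+\omega$ with initial value $\Phi(z_0)$. Put
$$\mathcal P(\omega)=\big(\log(M_j(\omega)M_j(0)^{-1})\bmod\mathfrak u_0\big)_j\in(\mathfrak g/\mathfrak u_0)^n.$$
This is a smooth map of real Banach spaces, and the solution closes if $\mathcal P(\omega)=0$. Variation of constants gives
$$d\mathcal P_0(\omega)=\Big(\int_{\gamma_j}\Phi\,\omega\,\Phi^{-1}\bmod \mathfrak u_0\Big)_j.$$

We claim that, for each $j$, the algebraic sum
$$\mathfrak w=\mathfrak u_0+\sum_{z\in\operatorname{int}I_j}\operatorname{Ad}_{\Phi(z)}\mathfrak g^+$$
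equals $\mathfrak g$, and that finitely many points $z$ suffice.

Fix $z\in\operatorname{int}I_j$. Since $U_0$ is normal in $U$, we may multiply $\Phi$ on the left by $F(z)^{-1}$ and assume $\Phi(z)\in G^+$. By (1), $\mathfrak w$ then contains the closed subspace $\ker d\pi_I$ of codimension three. Hence $\mathfrak w$ is closed.

Differentiate $\operatorname{Ad}_\Phi Z$ along $I_j$ at $z$, for $Z\in\mathfrak g^+$. This shows that $\mathfrak w\supset\lambda^{-1}[A,\mathfrak{sl}_2\mathbb C]$ for some nilpotent $A\neq0$. The space $[A,\mathfrak{sl}_2\mathbb C]$ is unitarily conjugate to the traceless upper triangular matrices, which $Z\mapsto cZ+\bar cZ^*$ maps onto $V$. By (1), $\mathfrak w=\mathfrak g$. Finitely many points suffice because one point already gives finite codimension. This proves the claim.

Let $z_1,\dots,z_k$ be all the points selected in this way. Take scalar bump forms of integral one on the edges, concentrated near these points. Approximate them on $\Gamma$ by holomorphic forms $\theta_i$ on $W$, using Mergelyan's theorem. Set $\eta(Z)=\sum Z_i\theta_i$ for $Z\in(\mathfrak g^+)^k$. Surjectivity of bounded operators is an open condition, so the claim shows that $d\mathcal P_0\circ\eta$ is surjective.

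The maps $Z\mapsto\mathcal P(\xi_m-\xi+\eta(Z))$ have values at $0$ tending to $0$. On a fixed small ball, their derivatives are uniformly close to this surjection. Graves' theorem [Gr] gives zeros $Z^{(m)}\to0$. Take $\eta_m=\eta(Z^{(m)})$. ∎

**Lemma 3.2.** *Let $K$ be a nonempty smoothly bounded compact set, possibly disconnected, in a connected open Riemann surface $W$. Let $S$ be the union of $K$ and finitely many disjoint smooth arcs that meet $K$ exactly at their endpoints, transversally. Suppose that $W$ deformation retracts onto $S$.*

*Let $f$ be an $H$-immersion near $K$, extended to each arc as a smooth regular curve. Then there are $H$-immersions $W\to X$ converging to $f$ uniformly on $S$ and smoothly on compact subsets of $\operatorname{int}K$.*

*Proof.* Near each component of $K$, represent $f$ by a frame $FB$ as in Proposition 2.1(2). Then $A$ takes values in $\mathbb CE$. Hence $df$ takes values in $[F]\Pi$, where $\Pi\subset V$ is the plane of off-diagonal matrices.

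Extend $[F]$ smoothly along each arc so that $[F]x_0=f$ and $f'\in[F]\Pi$. This is possible because the isometries satisfying these conditions at a given point form a connected set, a torus.

The map
$$(A,\alpha_0)\mapsto\lambda^{-1}A+\alpha_0-\lambda A^*\bmod\mathfrak u_0$$
is an isomorphism from $\mathbb CE\oplus\mathfrak{su}(2)$ onto the Killing fields whose value at $x_0$ lies in $\Pi$. So $[F]^{-1}d[F]$ lifts uniquely to a form $\alpha$ of this type on $S$, extending $F^{-1}dF$. We have $A\ne0$ because $f'\neq0$.

Extend $B$ smoothly along the arcs in $\mathcal B_+$, and set
$$\xi=B^{-1}\alpha B+B^{-1}dB=\lambda^{-1}aE+\xi^+.$$
Here $a$ is nowhere zero and $\xi^+$ is $\mathfrak g^+$-valued. Continue $F$ from a base point by solving $dF=F\alpha$ on the universal cover of $S$. It induces the single-valued map $[F]$. Thus $\Phi=FB$ closes, and $\pi\circ\Phi=f$ on $S$.

Since $S$ is a deformation retract of $W$, we can write $a=e^\varphi\theta$, where $\theta$ is a nowhere vanishing holomorphic form on $W$. The functions $\varphi$ and $\xi^+/\theta$ are continuous on $S$ and holomorphic in its interior. Approximate them by Mergelyan's theorem; truncating the series in $\lambda$ reduces this to the scalar case.

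We obtain potentials $\xi_m$ on $W$ converging to $\xi$ on $S$. Apply Lemma 3.1 with a graph $\Gamma\subset S$. The frames $\Phi_m$ converge to $\Phi$ on $S$, so the maps $\pi\circ\Phi_m$ are as required. ∎

## 4. Perturbations in a collar

The next two sections share the following setting. The surface $W$ is the union of a compact connected smoothly bounded domain $K$ and one annulus attached along each boundary curve. Each annulus has a conformal coordinate
$$r_0<|w|<r_1,\qquad r_0<1<r_1,$$
with $|w|\to r_0$ at $\partial K$. We write formulas for one annulus and apply them on all annuli simultaneously.

Put $W_1=K\cup\{|w|\le1\}$. Fix $r_2\in(r_0,1)$ and a smooth cutoff $\chi$ equal to $0$ near $K$ and to $1$ near $\{|w|\ge r_2\}$. Let $\mathcal C=\{r_2\le|w|\le1\}$. Estimates for frames are understood on compact subsets of the universal cover.

Suppose $t_m$ are holomorphic functions or 1-forms on $W\setminus K$, with values in a complex Banach space, that are exponentially small in $m$ on $\operatorname{supp}d\chi$. Solve $\bar\partial\epsilon_m=-\bar\partial(\chi t_m)$ with a Cauchy kernel. Then
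$$\chi t_m+\epsilon_m\ \text{ is holomorphic on }W,\qquad \epsilon_m\to0\ \text{ locally uniformly on }W.\tag{3}$$

**Lemma 4.1.** *Let $\xi$ be a potential on $W$ with a closing frame $\Phi$. Let $\xi_m$ be potentials on $W$ converging to $\xi$ locally uniformly in $\operatorname{int}W_1$. Suppose that $P_m=I+O(|w|^m)$ are holomorphic $G$-valued maps on $\mathcal C$ such that, uniformly on $\mathcal C$,*
$$P_m\xi_mP_m^{-1}-dP_mP_m^{-1}=\xi+O(\sqrt m\,|w|^m)+o(1).\tag{4}$$
*Let $\eta_m,\Phi_m$ be given by Lemma 3.1 with $\Gamma\subset K$. Then $\Phi_m\to\Phi$ locally uniformly in $\operatorname{int}W_1$, and $\Phi_mP_m^{-1}\to\Phi$ uniformly on $\mathcal C$.*

*Proof.* The first assertion is continuous dependence for linear differential equations.

Since $P_m^{\pm1}$ are bounded, (4) remains true after adding $\eta_m$ to $\xi_m$. Its left side is then the logarithmic derivative of $\Phi_mP_m^{-1}$. The error has $L^1$ norm $O(m^{-1/2})+o(1)$ on every radial segment of $\mathcal C$. Apply Gronwall's inequality, starting from $|w|=r_2$. ∎

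## 5. Moving the boundary along spheres

Let $\nu\in T_xX$ be a unit vector and let $0<r\le1$. Consider the sphere through $x$ with centre $\exp_x(D\nu/2)$. Let $\operatorname{Cap}_r(x,\nu)$ be the closed disc in this sphere with centre $x$ and intrinsic radius $|c|\arctan r$. It is congruent to $\Sigma(\{|\zeta|\le r\})$.

**Lemma 5.1.** *Let $L$ be a compact connected domain with real analytic boundary, equipped with a background metric, and let $z_0\in\operatorname{int}L$. Let $f$ be an $H$-immersion near $L$, and let $\nu$ be a continuous unit vector field along $f|_{\partial L}$. Fix $0<r\le1$ and $\varepsilon>0$.*

*Then $f$ can be approximated on any compact subset of $\operatorname{int}L$ by $H$-immersions $\tilde f$, defined near $L$, with the following properties.*

1. *For each $z\in L$, either $\operatorname{dist}(\tilde f(z),f(z))<\varepsilon$, or $\tilde f(z)$ is within $\varepsilon$ of $\operatorname{Cap}_r(f(q),\nu(q))$ for some $q\in\partial L$ within $\varepsilon$ of $z$.*
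2. *For $q\in\partial L$, the point $\tilde f(q)$ is within $\varepsilon$ of the boundary circle of $\operatorname{Cap}_r(f(q),\nu(q))$.*
3. *The intrinsic distances satisfy*
$$\operatorname{dist}_{\tilde f}(z_0,\partial L)>\operatorname{dist}_f(z_0,\partial L)+|c|\arctan r-\varepsilon.$$

*Proof.* Since $\partial L$ is real analytic, we can arrange the setting of Section 4 with $W_1=L$. Represent $f$ by $\xi$ and $\Phi=FB$, with $\xi_{-1}=aE$. For a column vector $y$ put
$$N(y)=\begin{pmatrix}-y_1y_2&y_1^2\\-y_2^2&y_1y_2\end{pmatrix}.$$
Then $N(y)^2=0$, $N(e_1)=E$, and $N(gy)=gN(y)g^{-1}$ whenever $\det g=1$.

**The model discs.** The Hopf bundle is trivial over any loop. So there is a continuous map $u:\partial L\to SU(2)$ such that $\zeta\mapsto F(q)u(q)\cdot\Sigma(r\zeta)$, $|\zeta|\le1$, parametrizes $\operatorname{Cap}_r(f(q),\nu(q))$. This parametrization equals
$$\Delta_q(\zeta)=\pi\big(\Phi(q)(I+\lambda^{-1}\zeta N(\sigma(q)))\big)$$
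for $\sigma=\sqrt r\,B^{-1}ue_1$.

Using Fejér's theorem, replace $\sigma$ by a nearby Laurent polynomial in $w$ with coefficients in $(\mathcal A^+)^2$. The discs $\Delta_q$ are then as $C^1$-close to the parametrized caps as we wish, uniformly in $q$.

**The perturbation.** On the annulus write $dw/(wa)=w^{-j}v^2$, where $j\in\{0,1\}$ and $v$ is holomorphic. Put
$$n=2m+j,\qquad t_m=\sqrt n\,w^mv\sigma,$$
so that $N(t_m)\,a=N(\sigma)\,d(w^n)$.

Let $y_m=e_1+\chi t_m+\epsilon_m$, with $\epsilon_m$ as in (3). By Sard's theorem we can add to $\epsilon_m$ an arbitrarily small constant vector so that $y_m|_{\lambda=0}:W\to\mathbb C^2$ has no zero. Then
$$\xi_m=\xi+\lambda^{-1}(N(y_m)-E)\,a$$
is a potential on $W$. It tends to $\xi$ locally uniformly in $\operatorname{int}L$. On $\mathcal C$,
$$\xi_m=\xi+\lambda^{-1}N(\sigma)\,d(w^n)+O(\sqrt m|w|^m)+o(1).\tag{5}$$

The matrix $P_m=I+\lambda^{-1}w^nN(\sigma)$ commutes with $N(\sigma)$, and
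$$dP_mP_m^{-1}=\lambda^{-1}N(\sigma)\,d(w^n)+O(|w|^n).$$
Hence (4) holds. Lemma 4.1 gives $H$-immersions $f_m=\pi\circ\Phi_m$ that converge smoothly to $f$ in $\operatorname{int}L$, and
$$\Phi_m=\Phi\,(I+\lambda^{-1}w^nN(\sigma))+o(1)\quad\text{on }\mathcal C.\tag{6}$$
This proves assertions 1 and 2, with $q=w/|w|$.

**Lengths.** Fix a small $\delta>0$. On the region $\delta\le|w|^n\le1$ put $\zeta=w^n$. There $|d\zeta|\ge n\delta|dw|$, so (5) gives
$$(\xi_m)_{-1}=\big(N(\sigma(q))|_{\lambda=0}+o(1)\big)\,d\zeta.$$
By (2) and (6), the length element of $f_m$ differs from that of $\Delta_q$ at $\zeta$ by $o(1)|d\zeta|$. If $\sigma$ was chosen accurately enough and $m$ is large, every path crossing this region has length at least
$$\int_\delta^1\frac{|c|\,r\,dt}{1+r^2t^2}-\frac\varepsilon3.$$

Before it first reaches the region, a path from $z_0$ has length at least $\operatorname{dist}_f(z_0,\partial L)-o(1)$, by smooth convergence in the interior. For small $\delta$ this proves assertion 3. ∎

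## 6. Extension outside a ball

In this section $X=\mathbb R^3$ or $\mathbb H^3$. Recall that $D$ is the diameter of a sphere of mean curvature $H$.

### A lower bound from one column

Let $y\in\mathbb C^2\setminus\{0\}$. Let $Y\in\mathcal A^2$ have no zero on the unit circle or at $\mu$, and let $u_Y$ be the harmonic function on the unit disc with boundary values $\log|Y|$. Define
$$\begin{aligned}
\mathbb R^3:&\qquad h_y(x)=-\frac{y^*xy}{|y|^2},&\quad s(Y)&=\frac{d}{dt}\Big|_{t=1^-}\big(u_Y(t)-\log|Y(t)|\big);\\
\mathbb H^3:&\qquad h_y(x)=-\log\frac{y^*x^{-1}y}{|y|^2},&\quad s(Y)&=2\big(\log|Y(\mu)|-u_Y(\mu)\big).
\end{aligned}$$

The eigenvalues of $x$ are $\pm|x|$ in the first case and $e^{\pm|x|}$ in the second. Hence $h_y(x)\le|x|$. For $x\ne x_0$, equality holds precisely when $y$ lies in one particular eigenline of $x$.

The functional $s$ is continuous, because $\log|Y|$ depends continuously on $Y$ in $C^2$ of the unit circle. It does not change when $Y$ is multiplied by a nonzero constant.

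**Lemma 6.1.**

1. *For $F\in U$ we have $s(Fb)=h_{F(\mu)b(\mu)}(F\cdot x_0)+s(b)$. In particular, $s$ is $U_0$-invariant.*
2. *If $Y$ is either column of $\Phi\in G$, then $|\pi(\Phi)|\ge s(Y)$.*
3. *For every $v\in\mathbb C$ we have $s\big((1,\lambda v)^t\big)>-D$.*

*Proof.* On the unit circle $|Fb|=|b|$, so $u_{Fb}=u_b$. Put $x=F\cdot x_0$ and $y=F(\mu)b(\mu)$. In $\mathbb R^3$, differentiation at $t=1$ gives
$$\frac d{dt}\log|Fb|=\frac{y^*xy}{|y|^2}+\frac d{dt}\log|b|.$$
In $\mathbb H^3$ we have $y^*x^{-1}y=|b(\mu)|^2$. These identities prove assertion 1.

For assertion 2, write $Y=Fb$, where $b$ is a column of $B$. Since $b$ is holomorphic in the disc, $\log|b|$ is subharmonic. Thus $\log|b|\le u_b$, with equality on the circle, and so $s(b)\le0$. Now apply assertion 1 and the inequality $h_y(x)\le|x|$.

The values in assertion 3 are
$$-\frac{|v|^2}{1+|v|^2}>-1\qquad\text{and}\qquad\log\frac{1+\mu^2|v|^2}{1+|v|^2}>2\log\mu,$$
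respectively. Both lower bounds equal $-D$. ∎

### Freezing a column

**Proposition 6.2.** *Let $K\subset\operatorname{int}L$ be compact connected smoothly bounded domains such that $L\setminus\operatorname{int}K$ is a union of annuli, each joining $\partial K$ to $\partial L$. Let $f$ be an $H$-immersion near $L$ with $|f|>R\ge0$ on $\partial K$.*

*Then $f$ can be approximated on $K$ by $H$-immersions $\tilde f$, defined near $L$, with*
$$|\tilde f|>R-D\quad\text{on }L\setminus\operatorname{int}K.$$

The loss $D$ is independent of $f$ and of the conformal moduli of the annuli.

*Proof.* Let $W$ be a slight open enlargement of $L$, and uniformize the annuli of $W\setminus K$. Scale the coordinate $w$ so that the circle $|w|=1$ is close enough to $\partial K$ that $|f|>R$ on $W_1\setminus\operatorname{int}K$. Choose $\rho\in(1,r_1)$ with $L\setminus K\subset\{|w|\le\rho\}$. Represent $f$ by $\xi$ and $\Phi=FB$, with $\xi_{-1}=aE$.

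**Step 1: a gauge adapted to both columns.** We construct a holomorphic map $g:\mathbb C^*\to\mathcal B$ such that
$$s(\Phi ge_i)>R-D\quad\text{on }|w|=1,\qquad i=1,2.\tag{7}$$

At each point of this circle, take the line of vectors $y$ with $h_y(f)=|f|$ and apply $F(\mu)^{-1}$ to it. This gives a smooth loop in $\mathbb{CP}^1$. It is single-valued because elements of $U_0$ equal $\pm I$ at $\mu$.

Perturb the loop slightly so that it misses $[0:1]$, and write it as $[1:\mu v(w)]$. By Lemma 6.1, the vector $b=(1,\lambda v)^t$ satisfies $s(Fb)>R-D$. For a constant $t>0$ put
$$\beta=\begin{pmatrix}1&0\\\lambda v&1\end{pmatrix}\begin{pmatrix}1&t\\0&1\end{pmatrix}\in\mathcal B_+.$$
Its columns are $b$ and $t(b+e_2/t)$. So for large $t$, both columns of $F\beta$ satisfy $s>R-D$ on the whole circle.

The loop $B^{-1}\beta$ in $\mathcal B_+$ is null-homotopic. It is therefore a finite product of exponentials of continuous maps into the Lie algebra of $\mathcal B$. Approximating these maps by Laurent polynomials in $w$ gives a map $g$ close to $B^{-1}\beta$ on the circle, and (7) follows.

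**Step 2: the perturbation.** Put $\psi=w^m$. Using (3), define
$$\xi_m=\xi+\chi\,gTg^{-1}\,d\psi+\epsilon_m.$$
The added form is holomorphic and $\mathfrak g^+$-valued, so $\xi_m$ is a potential on $W$.

The map $P_m=ge^{\psi T}g^{-1}$ commutes with $gTg^{-1}$. On $\mathcal C$ it satisfies
$$dP_mP_m^{-1}=gTg^{-1}d\psi+O(|w|^m).$$
Hence (4) holds, and Lemma 4.1 gives closing frames $\Phi_m$. Since $P_m$ takes values in $G^+$, the $H$-immersions $f_m=\pi\circ\Phi_m$ converge to $f$ uniformly on $W_1$, and smoothly on $K$. It remains to bound $|f_m|$ from below on $1\le|w|\le\rho$.

Set $\Psi=\Phi_mg$, omitting the index $m$. Then $f_m=\pi\circ\Psi$, and Lemma 4.1 gives
$$\Psi e^{-\psi T}=\Phi g+o(1)\quad\text{on }|w|=1.\tag{8}$$
On $r_2<|w|<r_1$ we have
$$\Psi^{-1}d\Psi=T\,d\psi+\begin{pmatrix}a_{11}&a_{12}\\a_{21}&-a_{11}\end{pmatrix}dw,\tag{9}$$
where the last term is $g^{-1}(\xi+\epsilon_m+\eta_m)g+g^{-1}dg$.

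The $\mathcal A$-valued holomorphic functions $a_{ij}$ are locally bounded independently of $m$. By Cauchy's estimates, so are their derivatives. Moreover,
$$a_{11}\ \text{ takes values in }\mathcal A^+,\tag{10}$$
because $\xi_{-1}=aE$ and $g$ is upper triangular at $\lambda=0$.

**Step 3: the rays on which $\psi$ is imaginary.** Let $w_0^m=\pm i$, and consider $w=tw_0$ for $1\le t\le\rho$. Put
$$\delta(t)=\int_{w_0}^{tw_0}a_{11}\,dw\in\mathcal A^+,\qquad Z(t)=\Psi\,e^{-(\psi+\delta)T}.$$
By (9), $Z'=Z\Omega$, where
$$\Omega=w_0\begin{pmatrix}0&a_{12}e^{2\delta}e^{2\psi}\\a_{21}e^{-2\delta}e^{-2\psi}&0\end{pmatrix},\qquad\psi=\pm it^m.$$
The matrix $\Omega$ is bounded independently of $m$ and $w_0$. By (8) and Gronwall's inequality, so is $Z$.

The derivative of $t^m$ is increasing and at least $m$. Integration by parts therefore gives $\int_1^te^{\pm2i\tau^m}d\tau=O(1/m)$. The other factors in $\Omega$ are bounded in $C^1$, so a second integration by parts gives
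$$\Theta(t):=\int_1^t\Omega=O(1/m).$$
Consequently
$$Z(t)-Z(1)=Z(t)\Theta(t)-\int_1^tZ\Omega\Theta=O(1/m).$$
Together with (8), this yields
$$Z(t)=(\Phi g)(w_0)+o(1),\tag{11}$$
uniformly in $t$ and $w_0$.

**Step 4: the sectors between the rays.** Let $w_*$ be any point with $t=|w_*|\in[1,\rho]$. Suppose first that $\operatorname{Re}\psi(w_*)\ge0$. Then $w_*$ is reached from a point $tw_0$ on one of the rays by a circular arc of angle at most $\pi/2m$, along which $\operatorname{Re}\psi$ is nondecreasing.

On this arc the columns $Y_1,Y_2$ of $e^{-\psi}\Psi$ satisfy
$$dY_1=(a_{11}Y_1+a_{21}Y_2)\,dw,\qquad dY_2=-2Y_2\,d\psi+(a_{12}Y_1-a_{11}Y_2)\,dw.$$
Their initial values are bounded, by Step 3. If $w'$ precedes $w$ on the arc, then $|e^{-2(\psi(w)-\psi(w'))}|\le1$. Variation of constants and Gronwall's inequality therefore bound $Y_1$ and $Y_2$ on the arc, independently of $m$.

The arc has length $O(1/m)$, so the first equation gives
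$$Y_1(w_*)=e^{\delta(t)}Z(t)e_1+O(1/m).$$
By (11), the first column of
$$\Psi_*=\Psi(w_*)\,e^{-(\psi(w_*)+\delta(t))T}$$
is $(\Phi g)(w_0)e_1+o(1)$.

By (10), the exponential factor lies in $G^+$, so $\pi(\Psi_*)=f_m(w_*)$. Lemma 6.1(2), the continuity of $s$, and (7) now give
$$|f_m(w_*)|\ge s(\Psi_*e_1)>R-D$$
for all large $m$, uniformly in $w_*$.

If $\operatorname{Re}\psi(w_*)\le0$, use an arc on which $\operatorname{Re}\psi$ is nonincreasing, and the columns of $e^{\psi}\Psi$. The same argument shows that the second column of $\Psi_*$ is $(\Phi g)(w_0)e_2+o(1)$, and the same bound follows. ∎

## 7. Proofs of Theorems A and B

The next lemma uses Nadirashvili's Pythagorean argument [Na]; compare [ADFL]. Here $X$ is any of the three space forms.

**Lemma 7.1.** *Let $f,L,z_0$ be as in Lemma 5.1, and let $\varepsilon,\Lambda>0$. Then $f$ can be approximated on any compact subset of $\operatorname{int}L$ by $H$-immersions $\tilde f$ near $L$ such that*
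$$\sup_L\operatorname{dist}(\tilde f,f)<\varepsilon,\qquad\operatorname{dist}_{\tilde f}(z_0,\partial L)>\Lambda.$$

*Proof.* Suppose $0<\operatorname{dist}(x,y)\le1$, and let $\nu\in T_xX$ point towards $y$. The restriction of $\operatorname{dist}(\cdot,y)^2$ to $\operatorname{Cap}_r(x,\nu)$ has a critical point at $x$. For small $r$ its Hessian is bounded in terms of $X$ and $H$ alone. Hence there is a constant $C=C(X,H)$ such that
$$\operatorname{dist}(x',y)^2\le\operatorname{dist}(x,y)^2+Cr^2\qquad\text{for }x'\in\operatorname{Cap}_r(x,\nu).\tag{12}$$

Fix a small $r$. Starting from $f_0=f$, we construct $H$-immersions $f_i$ near $L$, and write $d_i=\sup_L\operatorname{dist}(f_i,f)$.

Suppose $d_i<1$. By general position, choose a smooth map $y:\partial L\to X$ very close to $f|_{\partial L}$ with $y(q)\ne f_i(q)$ for all $q$. Apply Lemma 5.1 to $f_i$, with $\nu(q)$ pointing towards $y(q)$ and with a sufficiently small error. By (12), the resulting map $f_{i+1}$ satisfies
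$$d_{i+1}^2\le d_i^2+(C+1)r^2,\qquad\operatorname{dist}_{f_{i+1}}(z_0,\partial L)\ge\operatorname{dist}_{f_i}(z_0,\partial L)+\tfrac12|c|r.$$

After $k=\lceil2\Lambda/(|c|r)\rceil$ steps the intrinsic distance exceeds $\Lambda$. Throughout the process $d_i^2\le(C+1)kr^2=O(r)$. So it suffices to take $r$ small enough. ∎

**Proof of Theorem B.** Let $f_0$ be the given immersion and let $\varepsilon>0$. By Lemma 7.1 we can choose inductively $H$-immersions $f_j$ near $L$, and compact domains $K_j$ exhausting $\operatorname{int}L$, such that:

- $\sup_L\operatorname{dist}(f_j,f_{j-1})<2^{-j}\varepsilon$;
- $\operatorname{dist}_{f_j}(z_0,\partial K_j)>j$;
- $f_{j+1}$ is as close to $f_j$ in $C^j(K_j)$ as we wish.

The sequence converges uniformly on $L$ and smoothly in the interior. If the errors decrease fast enough, the length element of the limit on $K_j$ is at least half that of $f_j$. So the limit is a complete $H$-immersion of $\operatorname{int}L$, and it lies within $\varepsilon$ of $f_0$.

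For the last assertion, take a holomorphic function $\zeta$ without critical points near $L$ [GN]. Apply the result to $\Sigma(t\zeta)$ for small $t>0$, and compose with an isometry. ∎

**Lemma 7.2.** *Let $X=\mathbb R^3$ or $\mathbb H^3$, and let $f,L$ be as in Lemma 5.1. Suppose $|f|>R\ge0$ on a compact set $C$ with $\partial L\subset C\subset L$. Given $R'$, the map $f$ can be approximated on any compact subset of $\operatorname{int}L$ by $H$-immersions $\tilde f$ near $L$ with $|\tilde f|>R$ on $C$ and $|\tilde f|>R'$ on $\partial L$.*

*Proof.* Apply Lemma 5.1 with $r=1$ and with $\nu(q)$ pointing directly away from $x_0$. Orthogonal projection onto the geodesic through $x_0$ and $f(q)$ is 1-Lipschitz. It follows that $|x|\ge|f(q)|$ on the cap. It also follows that $|x|\ge|f(q)|+\delta_0$ on its boundary circle, where $\delta_0>0$ depends only on $X$ and $H$.

With a small enough error, the inequality on $C$ is preserved and $\min_{\partial L}|f|$ increases by at least $\delta_0/2$. Repeat this finitely many times. ∎

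**Proof of Theorem A.** We may enlarge $K$ to a nonempty smoothly bounded Runge compact set near which the given immersion is defined. If $K$ is empty, we start with a spherical cap on a small disc. Choose an exhaustion
$$K\Subset L_1\Subset L_2\Subset\cdots$$
of $M$ by connected Runge compact domains with real analytic boundary.

We use a standard fact of surface topology. Let $K'\subset\operatorname{int}L_j$ be a nonempty smoothly bounded Runge compact set. Then $L_j$ is obtained from $K'$ by adding 1-handles and collars. Hence $L_j$, and a slightly larger open domain, deformation retract onto a set $S=K'\cup(\text{arcs})$ as in Lemma 3.2. The complement in $L_j$ of a thin regular neighbourhood of $S$ is a union of collars.

Apply Lemma 3.2 to a slight enlargement of $K$. This gives an $H$-immersion $f_1$ near $L_1$ that approximates the given map on $K$.

We shall construct $H$-immersions $f_j$ near $L_j$, with $f_{j+1}$ approximating $f_j$ on $L_j$ as closely as we wish. If the errors decrease fast enough, the sequence converges smoothly on compact sets to an $H$-immersion $f_\infty:M\to X$ that approximates the given map. We can also ensure that on each $L_j$
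$$|df_\infty|\ge\tfrac12|df_j|,\qquad \operatorname{dist}(f_\infty,f_j)<1.$$

*The case $X=\mathbb S^3$.* Given $f_j$, use Lemma 3.2 to approximate it on $L_j$ by an $H$-immersion near $L_{j+1}$. Then use Lemma 7.1 to arrange that $\operatorname{dist}_{f_{j+1}}(z_0,\partial L_{j+1})>j$. The limit is complete.

*The cases $X=\mathbb R^3$ and $X=\mathbb H^3$.* We arrange that
$$|f_j|>j+D\ \text{ on }\partial L_j,\qquad|f_{j+1}|>j\ \text{ on }L_{j+1}\setminus\operatorname{int}L_j.\tag{13}$$
After composition with an isometry close to the identity, $f_1(\partial L_1)$ misses $x_0$. Lemma 7.2 then gives the first inequality for $j=1$. Given $f_j$, we proceed in three steps.

1. Enlarge $L_j$ slightly to a domain $K'$ with $|f_j|>j+D$ on $K'\setminus\operatorname{int}L_j$. Choose $S\supset K'$ in $L_{j+1}$ as above. Extend $f_j$ to the arcs by regular curves in the connected set $\{|x|>j+D\}$. Lemma 3.2 gives an approximating $H$-immersion $f'$ near $L_{j+1}$. For a thin regular neighbourhood $K''$ of $S$, it satisfies $|f'|>j+D$ on $K''\setminus\operatorname{int}L_j$.

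2. Apply Proposition 6.2 to $K''\subset L_{j+1}$ with $R=j+D$. This gives an approximating $H$-immersion $f''$ with $|f''|>j$ on $L_{j+1}\setminus\operatorname{int}L_j$.

3. Apply Lemma 7.2 to $f''$ with $C=L_{j+1}\setminus\operatorname{int}L_j$, $R=j$ and $R'=j+1+D$. The result is $f_{j+1}$.

This proves (13). Therefore $|f_\infty|>j-1$ on $L_{j+1}\setminus L_j$ for every $j$. So $f_\infty$ is proper, and hence complete. ∎

## 8. Proof of Theorem C

By Theorem A and a diagonal argument, it suffices to prove the following. Near each smoothly bounded connected Runge compact domain $L\subset M$, there are $h$-immersions, for all small $h\neq0$, that converge smoothly to $f$ as $h\to0$.

Flat conformal minimal immersions can be approximated by nonflat ones [AFL, Chapter 3], so we assume that $f$ is nonflat. We use a rescaled monodromy problem, as in Traizet [Tr].

Let $W$ be a slight open enlargement of $L$, and let $\gamma_1,\dots,\gamma_n$ be free generators of $\pi_1(W,z_0)$. Regard $f$ as $V$-valued. The form $\phi=-\partial f$ is holomorphic, nilpotent and nowhere zero. Its periods lie in $\mathfrak{su}(2)$, because $\phi+\phi^*=-df$.

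By [AF1, Lemma 5.1], there is a holomorphic family $\phi_v$ of nowhere vanishing nilpotent holomorphic forms on $W$, for $v$ near $0\in\mathbb C^N$, with the following properties: $\phi_0=\phi$, and the period map
$$v\mapsto\Big(\int_{\gamma_j}\phi_v\Big)_j\in(\mathfrak{sl}_2\mathbb C)^n$$
is a submersion at $0$. Restrict $v$ to a real subspace on which the Hermitian parts of the periods have invertible differential at $0$.

Choose holomorphic forms $\theta_i$ with $\int_{\gamma_j}\theta_i=\delta_{ij}$, and put $k(\lambda)=(\lambda-1)^2/\lambda$. For $t\in\mathbb R$ and $Z\in(\mathfrak g^+)^n$ consider
$$\xi=t\,k(\lambda)\Big(\phi_v+\lambda\sum_iZ_i\theta_i\Big),\qquad d\Phi=\Phi\xi,\quad\Phi(z_0)=I.$$
For $t\neq0$, the form $\xi$ is a potential. The Picard series shows that the monodromies have the form $\exp(tk\,m_j)$, where $m_j(t,v,Z)\in\mathfrak g$ is analytic near the origin and
$$m_j(0,v,Z)=\int_{\gamma_j}\phi_v+\lambda Z_j.$$

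We have $\mathfrak g=\mathfrak u\oplus V\oplus\lambda\mathfrak g^+$. So the implicit function theorem gives real analytic $v(t)$ and $Z(t)$, vanishing at $t=0$, for which every $m_j$ lies in $\mathfrak u$. The function $k$ is real on the unit circle and has a double zero at $\lambda=1$. Hence $tk\,m_j\in\mathfrak u_0$, and $\Phi$ closes.

Thus $\pi\circ\Phi$ is a $2$-immersion of $W$ for small $t\ne0$. By (1), with $c=-1$,
$$\pi\circ\Phi=-t\int_{z_0}^z(\phi+\phi^*)+O(t^2)=t\,\big(f-f(z_0)\big)+O(t^2).$$
For $t=h/2$, the map $f(z_0)+t^{-1}\pi\circ\Phi$ is therefore an $h$-immersion near $L$. It depends real analytically on $h$ and extends to $h=0$ with value $f$. ∎
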